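\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\def\E{\mathbb{E}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\z{\mathbf{z}}
\def\ob{\mathbf{o}}
\def\A{\mathcal{A}}
\def\U{\mathcal{U}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dist}{dist}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ass}{Assumption}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}
\title{Analytic dependence of the law of the stochastic heat equation on its noise coefficient}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct a convergent parametrix expansion for the finite-dimensional densities of stochastic heat equations on the line with multiplicative space-time white noise. The noise covariance is bounded, uniformly elliptic and Dini continuous, and no smallness is required. We deduce that the densities are holomorphic functions of the coefficients wherever the real part of the covariance is uniformly positive. In particular, the perturbation series around the linear equation converges, and the finite-dimensional laws are Lipschitz functions of the coefficients in total variation.
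\end{abstract}

\section{Introduction}

Let $d\ge1$, $T>0$ and let $W$ be an $\R^d$-valued space-time white noise on $D:=(0,T]\times\R$. We consider the system
\begin{equation}\label{eq:she}
\left\{\begin{array}{l}
\partial_tu=\frac12\partial_x^2u+b(t,x,u)+\sigma(t,x,u)\dot W,\\[2pt]
u(0,\cdot)=u_0,
\end{array}\right.
\end{equation}
with covariance $a:=\sigma\sigma^\top$. Given distinct points $z_1,\dots,z_m$ of $D$, we study the map
\begin{equation}\label{eq:map}
(a,b)\longmapsto \text{law of }\big(u(z_1),\dots,u(z_m)\big).
\end{equation}
Formal perturbation theory, as used in physics since \cite{MSR}, expands this map in powers of the nonlinearity around a Gaussian solution. Our question is whether such an expansion converges, and more generally whether \eqref{eq:map} is analytic.

For an elliptic diffusion in finite dimension, the answer comes from the parametrix method of Levi \cite{Friedman}. One freezes the diffusion matrix and corrects the error by a series of Gaussian integrals. H\"older continuity is enough, and the series yields stability estimates with respect to the coefficients \cite{KKM}. It also has a probabilistic reading, in which the frozen coefficient is updated at random times \cite{BKH,HTT}.

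Much less is known for \eqref{eq:she}. When the coefficients are smooth, Malliavin calculus gives smooth joint densities \cite{BP} and bounds on the one-point and two-point densities \cite{DKN}. It uses more derivatives of $\sigma$ at each order and does not provide a convergent expansion.

Bass and Perkins \cite{BassPerkins} carried a freezing argument over to infinite dimension in order to prove uniqueness in law. Their noise coefficient is a nonlocal operator which must map continuous functions to functions with several derivatives. The pointwise coefficients of \eqref{eq:she} are therefore outside the scope of that perturbative approach.

For pointwise coefficients, Mytnik and Perkins \cite{MP} proved pathwise uniqueness when $\sigma$ is H\"older of exponent larger than $3/4$. For the scalar nondegenerate equation, Han recently obtained uniqueness in law for exponents larger than $2/3$ \cite{Han1}, and then, without drift, for every positive exponent \cite{Han2}. These results show that the map \eqref{eq:map} is well defined. We know of no result giving a convergent expansion of this map, or its analyticity, even for smooth $\sigma$.

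In this paper, we prove both when $a$ is bounded, uniformly elliptic and Dini continuous in $u$, and $b$ is bounded and continuous in $u$. Theorem~\ref{thm:main} writes the density of \eqref{eq:map} as a series of explicit finite-dimensional integrals which converges faster than any geometric series. The sum is holomorphic in $(a,b)$ on the whole complex domain where $\re a$ is uniformly positive. It follows that the Taylor series around a suitable linear equation converges to the true density, however large the nonlinearity. We also obtain Lipschitz stability in total variation and, for flat initial data, analyticity in time on a slit plane.

The difficulty is that the switching times of the usual method become switching points in space-time. A point at parabolic distance $r$ from the later ones carries a second order weight of size $r^{-3}$, which just fails to be integrable. Moreover, the $n$ weights of the $n$-th term all act on one correlated Gaussian vector, and a separate estimate of each loses a power of $n!$. We use three ingredients.
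\begin{enumerate}
\item The coefficient is frozen along the Gaussian conditional mean of the field given its values at the later points. The freezing errors are then controlled by orthonormal innovations. Freezing at the terminal value goes back to Levi, and freezing along a curve is used in finite dimension in \cite{DM}.
\item All the weights are bounded at once, by Cauchy's inequality and a Carleson type embedding for solutions of the heat equation.
\item The integral over the switching points is compared with the law of a point process whose intensity has the same singularity as the weights. For diffusions, adapting the law of the switching times to the weights was proposed in \cite{DOW} and \cite{AKH} as a way to control a variance. Here the intensity depends on all the points already chosen.
\end{enumerate}

\section{Notations}

For $z=(t,x)$ we set $|z|:=|t|^{1/2}\vee|x|$. We write $z_j=(t_j,x_j)$ and $w=(t_w,x_w)$. Vectors carry the Euclidean norm, matrices carry the operator norm, and $A:B:=\sum_{k,l}A_{kl}B_{kl}$. The heat kernel is $p(t,x):=(2\pi t)^{-1/2}e^{-x^2/2t}$ for $t>0$, and $p(t,x):=0$ for $t\le0$. The initial condition $u_0$ is deterministic, bounded and measurable, and $h(t,x):=\int p(t,x-x')u_0(x')dx'$.

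For a complex symmetric matrix $\Sigma$ with $\re\Sigma>0$, let
\[
g(\Sigma,y):=\det(2\pi\Sigma)^{-1/2}\exp\big(-\tfrac12y^\top\Sigma^{-1}y\big).
\]
We take the branch of the square root which is positive for real $\Sigma$. This function is holomorphic in $\Sigma$ and entire in $y$. In dimension zero, $g:=1$.

We fix a concave increasing function $\omega$ on $[0,\infty)$ with
\[
\omega(0)=0,\qquad\int_0^1\frac{\omega(r)}r\,dr<\infty .
\]
An example is $\omega(r)=r^\beta$ with $\beta\in(0,1]$. Consider pairs $(a,b)$ of Borel functions of $(z,v)\in D\times\R^d$, where $a$ takes complex symmetric $d\times d$ values, and $b$ takes values in $\C^d$ and is continuous in $v$. Let $\mathcal B$ be the complex Banach space of such pairs for which
\[
\|(a,b)\|:=\sup|a|+\sup_{z,\,v\ne v'}\frac{|a(z,v)-a(z,v')|}{\omega(|v-v'|)}+\sup|b|<\infty .
\]
The following assumption is in force throughout the paper.

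\begin{ass}\label{ass:1}
For some $0<\lambda\le\Lambda$, the pair $(a,b)$ belongs to
\[
\U_{\lambda,\Lambda}:=\{(a,b)\in\mathcal B:\ \re a\ge\lambda I,\ \|(a,b)\|\le\Lambda\}.
\]
\end{ass}

The union $\U$ of the sets $\U_{\lambda,\Lambda}$ is open in $\mathcal B$. We set $\kappa:=2\Lambda^2/\lambda$. The letter $C$ denotes constants depending only on $d,T,\omega,\lambda,\Lambda$. The second assumption is needed only when we speak of the equation itself.

\begin{ass}\label{ass:2}
The coefficients are real, $a=\sigma\sigma^\top$ with $\sigma$ Borel, and $u$ is a weak solution of \eqref{eq:she}. That is, on some filtered space carrying a white noise $W$, the field $u$ is predictable and $u(z)=M_T(z)$ a.s.\ for each $z\in D$, where
\begin{equation}\label{eq:M}
M_s(z):=h(z)+\int_{(0,s]\times\R}p(z-w)\big[b(w,u(w))\,dw+\sigma(w,u(w))\,W(dw)\big].
\end{equation}
\end{ass}

The process $s\mapsto M_s(z)$ is a continuous semimartingale, equal to $u(z)$ for $s\ge t$.

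For a family $\z=(z_1,\dots,z_N)$ of distinct points of $D$ and values $y=(y_1,\dots,y_N)\in(\R^d)^N$, we use the following objects.
\begin{itemize}
\item $J_s:=\{j:t_j>s\}$, and $\Gamma_s$ is the matrix
\[
(\Gamma_s)_{jk}:=\int_{t_w>s}p(z_j-w)p(z_k-w)\,dw,\qquad j,k\in J_s,
\]
identified with $\Gamma_s\otimes I_d$. It is positive definite, because $-(\partial_t+\frac12\partial_x^2)\,p(z_j-\cdot)=\delta_{z_j}$ and the Dirac masses are linearly independent. We write $|y|_{\Gamma_s}^2:=y^*\Gamma_s^{-1}y$.

\item For $w\in D$, let $\sum_{j\in J_{t_w}}c_j(w)p(z_j-\cdot)$ be the orthogonal projection of $p(w-\cdot)$, in $L^2(D)$, on the span of the functions $p(z_j-\cdot)$, $j\in J_{t_w}$. The \emph{predictor} and the \emph{frozen covariance} are
\begin{equation}\label{eq:freeze}
\mu_y(w):=h(w)+\sum_{j\in J_{t_w}}c_j(w)\big(y_j-h(z_j)\big),\qquad \bar a_y(w):=a(w,\mu_y(w)).
\end{equation}
Thus $\mu_y(w)$ is the conditional mean at $w$ of the solution of the linear equation, given its values at the points strictly later than $w$. For fixed $\z$, the coefficients $c_j(w)$ are bounded in $w$.

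\item $\Sigma_s(y)$ is the block matrix
\[
\Sigma_s(y)_{jk}:=\int_{t_w>s}p(z_j-w)p(z_k-w)\,\bar a_y(w)\,dw,\qquad j,k\in J_s .
\]
It involves only the points and values indexed by $J_s$.

\item On functions of $X=(X_j)_j$, with $X_j\in\R^d$, we let $\nabla_w:=\sum_jp(z_j-w)\nabla_{X_j}$ and, for $v\in\R^d$,
\begin{equation}\label{eq:A}
\A(w,v):=\tfrac12\big(a(w,v)-\bar a_y(w)\big):\nabla_w\nabla_w^\top+b(w,v)\cdot\nabla_w .
\end{equation}
These operators have constant coefficients in $X$, so they commute. They involve only the points strictly later than $w$.
\end{itemize}

\section{Parametrix representation using space-time switching points}\label{sec:rep}

We fix $m\ge1$ distinct \emph{observation points} $\ob=(z_1,\dots,z_m)$, and set $t_*:=\max_{j\le m}t_j$. We write $y_\ob=(y_1,\dots,y_m)$ and $h_\ob=(h(z_j))_{j\le m}$, and denote by $\Gamma_\ob$ the matrix $\Gamma_0$ of the family $\ob$.

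Let $\Delta_n$ be the set of \emph{switching points} $(z_{m+1},\dots,z_{m+n})\in D^n$ such that
\[
t_*>t_{m+1}>\dots>t_{m+n}
\]
and none of these $n$ times belongs to $\{t_1,\dots,t_m\}$. Put $N:=m+n$, $\z:=(z_1,\dots,z_N)$ and $\tau:=t_N$, with $\tau:=t_*$ if $n=0$. Products over $i>m$ run over the switching points. For $0\le s<\tau$ and $y,X\in(\R^d)^{J_s}$, define
\begin{equation}\label{eq:H}
H^\z_s(y,X):=\Big(\prod_{i>m}\A(z_i,y_i)\Big)\,g\big(\Sigma_s(y),y-X\big).
\end{equation}
The derivatives act on $X$ only, with $y$ held fixed. The terms of the expansion are
\begin{equation}\label{eq:qn}
q_n(y_\ob):=\int_{\Delta_n}\int_{(\R^d)^n}H_0^\z\big(y,(h(z_j))_{j\le N}\big)\prod_{i>m}dy_i\,dz_i .
\end{equation}
For $n=0$ there is no integration. Absolute convergence is proved in Section~\ref{sec:conv}.

To relate \eqref{eq:qn} to the equation, suppose that Assumption~\ref{ass:2} holds, and let $\varphi$ be a bounded continuous function on $(\R^d)^m$. Write $M_s$ for $(M_s(z_j))_{j\in J_s}$. For $s<\tau$ and $t_w<\tau$, set
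\begin{align*}
\Phi_s^\z&:=\int\varphi(y_\ob)\,H_s^\z(y,M_s)\prod_{j\in J_s}dy_j,\\
\Psi^\z(w)&:=\int\varphi(y_\ob)\,\big(\A(w,u(w))H_{t_w}^\z\big)(y,M_{t_w})\prod_{j\in J_{t_w}}dy_j .
\end{align*}
In both formulas, an argument $y_j$ of $\varphi$ which is not integrated is set equal to $u(z_j)$.

\begin{lem}\label{lem:ito}
Under Assumptions~\ref{ass:1} and~\ref{ass:2}, if $0\le s_0<s_1<\tau$ and $J_{s_0}=J_{s_1}$, then
\[
\E[\Phi_{s_1}^\z]-\E[\Phi_{s_0}^\z]=\int_{s_0<t_w<s_1}\E[\Psi^\z(w)]\,dw .
\]
\end{lem}

\begin{proof}
Fix $y$. On $[s_0,s_1]$, the map $s\mapsto\Sigma_s(y)$ is Lipschitz and $\lambda\Gamma_s\le\Sigma_s(y)\le\Lambda\Gamma_s$. The Gaussian density solves the heat equation in its covariance. Hence, for a.e.\ $s$,
\[
\partial_sH_s^\z=-\frac12\int_\R\bar a_y(w):\nabla_w\nabla_w^\top H_s^\z\,dx,\qquad w=(s,x).
\]
It\^o's formula and \eqref{eq:M} then show that
\[
H_s^\z(y,M_s)-\int_{s_0<t_w<s}\big(\A(w,u(w))H^\z_{t_w}\big)(y,M_{t_w})\,dw
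\]
is a local martingale on $[s_0,s_1]$.

The function $H^\z_s$ and its first two derivatives in $X$ are bounded by $C'e^{-|y-X|^2/C'}$, where $C'$ depends on $\z$ and $s_1$. The kernels $p(z_j-w)$, $j\in J_{s_1}$, are bounded for $t_w\le s_1$ and have integral one in $x_w$. The local martingale is therefore a martingale. We multiply it by $\varphi(y_\ob)$, which is bounded and known at time $s_0$, take expectations and integrate in $y$. The same bounds justify Fubini's theorem.
\end{proof}

The next lemma describes what happens when $s$ reaches the time of a point of the family. Its proof is in Appendix~\ref{app:limit}.

\begin{lem}\label{lem:limit}
Under Assumptions~\ref{ass:1} and~\ref{ass:2}, each of the following limits holds a.s.
\begin{enumerate}
\item If $t<\tau$ is the time of an observation point, then $\Phi_s^\z\to\Phi_t^\z$ as $s\uparrow t$.
\item $\Phi^\ob_s\to\varphi(u(z_1),\dots,u(z_m))$ as $s\uparrow t_*$.
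\item If $(z_{m+1},\dots,z_N,w)\in\Delta_{n+1}$, then $\Phi_s^{(\z,w)}\to\Psi^\z(w)$ as $s\uparrow t_w$.
\end{enumerate}
\end{lem}

By items 2 and 3, the limit $\Phi^\z_{\tau-}$ exists for every $n\ge0$. Item 3 says that the error made with $n$ switching points is the terminal value of the same construction with $n+1$ points. This allows us to iterate.

\section{Convergence analysis in the case of Dini coefficients}\label{sec:conv}

For a switching point $z_i$, let
\[
r_i:=\min\{|z_j-z_i|:\ t_j>t_i\}
\]
be its distance to the later points of $\z$. We introduce
\[
k(r):=r^{-3}e^{-r^2/(32T)},\qquad K(r):=\omega(\sqrt r)\,k(r)+k(r)^{1/2}.
\]
The Dini condition gives
\begin{equation}\label{eq:eta}
\eta(r):=\int_{|w|<r}K(|w|)\,dw=12\int_0^rK(\rho)\rho^2d\rho\xrightarrow[r\to0]{}0 .
\end{equation}
Also, $K^*(r):=\sup_{\rho\ge r}K(\rho)$ is finite for $r>0$, and $K^*(r)\le Ce^{-r^2/(64T)}$ for $r\ge1$.

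We begin with a deterministic lemma, proved in Appendix~\ref{app:caloric}. Its constants depend neither on the number of points nor on their positions.

\begin{lem}\label{lem:caloric}
Let $0\le s<\tau$ and $\psi=\sum_{j\in J_s}c_j\,p(z_j-\cdot)$ with $c_j\in\C^d$. Denote by $\|\psi\|_s=(c^*\Gamma_sc)^{1/2}$ its norm in $L^2((s,T)\times\R)$. Then
\begin{equation}\label{eq:bessel}
\sum_{i>m}\frac{|\psi(z_i)|^2}{k(r_i)}\le C\|\psi\|_s^2
\end{equation}
and
\begin{equation}\label{eq:L1}
\int_{t_w>s}|\psi(w)|\,dw\le C\sqrt N\,\|\psi\|_s .
\end{equation}
\end{lem}

\begin{prop}\label{prop:weights}
Under Assumption~\ref{ass:1},
\begin{equation}\label{eq:H0}
\int\big|H_0^\z\big(y,(h(z_j))_j\big)\big|\prod_{i>m}dy_i\le C^N\,g(2\kappa\Gamma_\ob,y_\ob-h_\ob)\prod_{i>m}K(r_i).
\end{equation}
If Assumption~\ref{ass:2} also holds, then
\begin{equation}\label{eq:Phi}
\sup_{s<\tau}\E\big[|\Phi^\z_s|^2\big]^{1/2}\le C^N\|\varphi\|_\infty\prod_{i>m}K(r_i).
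\end{equation}
\end{prop}

\begin{proof}
Fix $s<\tau$. The proof has five steps.
\begin{enumerate}
\item \emph{Bounding the Gaussian density at complex arguments.}
Let $S:=\Gamma_s^{-1/2}\Sigma_s(y)\Gamma_s^{-1/2}$. If $c,c'$ define $\psi,\psi'$ as in Lemma~\ref{lem:caloric}, then
\[
c^*\Sigma_s(y)c'=\int_{t_w>s}\psi^*\,\bar a_y\,\psi'\,dw .
\]
Hence $\re S\ge\lambda I$ and $|S|\le\Lambda$. Since $S$ is symmetric, $\re S$ is also its Hermitian part. All singular values of $S$ are thus at least $\lambda$, and
\[
\re(S^{-1})=S^{-1}(\re S)(S^{-1})^*\ge\lambda\Lambda^{-2}I .
\]
For real $\xi$ and complex $v$, it follows that
\[
\re\big[(\xi-v)^\top S^{-1}(\xi-v)\big]\ge\frac{\lambda}{\Lambda^2}|\xi|^2-\frac2\lambda|\xi||v|-\frac{|v|^2}\lambda\ge\frac{|\xi|^2}\kappa-C|v|^2 .
\]
Therefore, for real $y,X$ and complex $v$,
\begin{equation}\label{eq:gauss}
\big|g(\Sigma_s(y),y-X-v)\big|\le C^Ne^{C|v|^2_{\Gamma_s}}\,g(\kappa\Gamma_s,y-X).
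\end{equation}

\item \emph{Bounding the derivatives.}
For $\theta=(\theta_i)_{i>m}\in(\C^d)^n$, set $v(\theta)_j:=\sum_{i>m}p(z_j-z_i)\theta_i$. Applying $\nabla_{z_i}$ to a function of $X$ amounts to differentiating its value at $X+v(\theta)$ with respect to $\theta_i$, at $\theta=0$.

With $\psi$ as in Lemma~\ref{lem:caloric}, we have $c^*v(\theta)=\sum_{i>m}\psi(z_i)^*\theta_i$. Taking the supremum over $c^*\Gamma_sc\le1$ and using \eqref{eq:bessel}, we get
\[
|v(\theta)|^2_{\Gamma_s}\le C\sum_{i>m}k(r_i)|\theta_i|^2 .
\]
On the polydisc where each coordinate of $\theta_i$ has modulus at most $k(r_i)^{-1/2}$, the right-hand side is at most $Cn$.

Now expand the product in \eqref{eq:H}. There are at most $(d^2+d)^n$ terms, each of order one or two in every $\theta_i$. Cauchy's inequality on the polydisc and \eqref{eq:gauss} give
\begin{equation}\label{eq:cauchy}
|H_s^\z(y,X)|\le C^Ng(\kappa\Gamma_s,y-X)\prod_{i>m}\Big[\omega\big(|y_i-\mu_y(z_i)|\big)k(r_i)+k(r_i)^{1/2}\Big].
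\end{equation}

\item \emph{Bounding the freezing errors.}
For $i>m$, write
\[
p(z_i-\cdot)-\sum_{j\in J_{t_i}}c_j(z_i)p(z_j-\cdot)=\varsigma_i\,e_i,\qquad\varsigma_i>0,\quad\|e_i\|_{L^2(D)}=1 .
\]
The function $e_i$ is orthogonal to $p(z_j-\cdot)$ whenever $t_j>t_i$. The switching times are distinct, so the family $(e_i)_{i>m}$ is orthonormal. Comparing the projection with the kernel of the nearest later point, the standard estimate $\|p(z-\cdot)-p(z'-\cdot)\|^2_{L^2(D)}\le C|z-z'|$ gives $\varsigma_i^2\le Cr_i$.

Define the innovations $\zeta_i(y):=(y_i-\mu_y(z_i))/\varsigma_i$. By concavity,
\[
\omega(\varsigma_i|\zeta_i|)\le(1+|\zeta_i|)\,\omega(\varsigma_i)\le C(1+|\zeta_i|)\,\omega(\sqrt{r_i}).
\]
Thus \eqref{eq:cauchy} becomes
\begin{equation}\label{eq:point}
|H_s^\z(y,X)|\le C^Ng(\kappa\Gamma_s,y-X)\prod_{i>m}K(r_i)\big(1+|\zeta_i(y)|\big).
\end{equation}

\item \emph{Proof of \eqref{eq:H0}.}
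Let $\tilde y_j:=y_j-h(z_j)$. If $e_i=\sum_j\alpha_{ij}p(z_j-\cdot)$, then $\zeta_i(y)=\sum_j\alpha_{ij}\tilde y_j$. Since the $e_i$ are orthonormal, $\sum_i|\zeta_i(y)|^2\le|\tilde y|^2_{\Gamma_0}$. Hence
\[
g(\kappa\Gamma_0,\tilde y)\prod_{i>m}(1+|\zeta_i|)\le C^ng(\kappa\Gamma_0,\tilde y)\,e^{|\tilde y|^2_{\Gamma_0}/(4\kappa)}\le C^Ng(2\kappa\Gamma_0,\tilde y).
\]
Integrating out the variables $y_i$, $i>m$, leaves the marginal density $g(2\kappa\Gamma_\ob,y_\ob-h_\ob)$.

\item \emph{Proof of \eqref{eq:Phi}.}
Let $W'$ be an independent white noise, and set
\[
Y_j:=M_s(z_j)+\sqrt\kappa\int_{t_w>s}p(z_j-w)\,W'(dw),\qquad j\in J_s .
\]
Given $M_s$, the vector $Y$ has density $g(\kappa\Gamma_s,\cdot-M_s)$. By \eqref{eq:point} and Jensen's inequality, it suffices to bound $\E\prod_i(1+|\zeta_i(Y)|)^2$ by $C^N$. We have
\[
\prod_{i>m}(1+|\zeta_i|)^2\le\sum_{\theta\in\{-2,2\}^{nd}}\exp\Big(\sum_{i>m}\theta_i\cdot\zeta_i\Big).
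\]
For each such $\theta$, put $\psi:=\sum_i\theta_ie_i$, so that $\|\psi\|_0^2=4nd$. Then
\[
\sum_{i>m}\theta_i\cdot\zeta_i(Y)=\int_{t_w\le s}\psi^\top\big[b\,dw+\sigma\,W(dw)\big]+\sqrt\kappa\int_{t_w>s}\psi^\top W'(dw).
\]
The drift term is at most $CN$, by \eqref{eq:L1} at time $0$. The rest is the terminal value of a continuous martingale with bracket at most $4nd\kappa$. Each of the $2^{nd}$ exponentials therefore has expectation at most $e^{CN}$.\qedhere
\end{enumerate}
\end{proof}

It remains to integrate over the switching points. Set
\[
I_n:=\int_{\Delta_n}\prod_{i>m}K(r_i)\,dz_i,\qquad I_0:=1 .
\]

\begin{prop}\label{prop:In}
For every $\varepsilon>0$, there is a constant $C_\varepsilon$ depending only on $\varepsilon,T,\omega$ such that $I_n\le C_\varepsilon^m\varepsilon^n$ for all $n\ge0$, all $m\ge1$ and all observation points.
\end{prop}

\begin{rem}
Integrating the points one at a time only gives a bound of order $C^n(m+n)!/m!$, because a new point can lie close to any of the previous ones. The proof below uses the ordering of the times to remove this factorial.
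\end{rem}

\begin{proof}
Fix $A>0$. Using \eqref{eq:eta}, choose successively $\rho\in(0,1]$, $\nu>0$ and $\rho'\in(0,1]$ such that
\[
A\,\eta(\rho)\le1,\qquad\nu=ATK^*(\rho),\qquad Ae^{\nu}\eta(\rho')\le1 .
\]
\begin{enumerate}
\item \emph{The intensity.}
Put $\tau_0:=t_*$ and $\tau_l:=t_{m+l}$ for $l\ge1$. Let $S_0:=\{x_1,\dots,x_m\}$. Obtain $S_l$ from $S_{l-1}$ by adding the segment which joins $x_{m+l}$ to its nearest point in $S_{l-1}$, the leftmost one in case of a tie. Then $S_l$ is a union of at most $m$ compact intervals, it contains $x_1,\dots,x_{m+l}$, and
\[
\operatorname{Leb}(S_n)=\sum_{l=0}^{n-1}\dist(x_{m+l+1},S_l).
\]
For $0<t_w<\tau_l$, let $r(w)$ be the distance from $w$ to those of $z_1,\dots,z_{m+l}$ which are strictly later than $w$. Let $\delta(w):=\dist(x_w,S_l)$, and note that $\delta(w)\le r(w)$. Define
\[
\ell_l(w):=A\,K(r(w))\,e^{\nu\delta(w)} .
\]
This function is integrable on $(0,\tau_l)\times\R$ and depends only on $z_1,\dots,z_{m+l}$. Moreover,
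\begin{equation}\label{eq:prodl}
\prod_{l=0}^{n-1}\ell_l(z_{m+l+1})=A^ne^{\nu\operatorname{Leb}(S_n)}\prod_{i>m}K(r_i).
\end{equation}

\item \emph{The total mass.}
Let
\[
L:=\sum_{l=0}^{n-1}\int_{\tau_{l+1}<t_w<\tau_l}\ell_l(w)\,dw .
\]
For any integrable $f\ge0$, we have $\int_0^{\tau_l}f(t)\exp(-\int_t^{\tau_l}f)\,dt\le1$. Integrating first in $z_{m+n}$, then in $z_{m+n-1}$, and so on, we obtain
\begin{equation}\label{eq:mass}
\int_{\Delta_n}e^{-L}\prod_{l=0}^{n-1}\ell_l(z_{m+l+1})\prod_{i>m}dz_i\le1 .
\end{equation}
The integrand is the density of the first $n$ points of a point process run backward in time with intensity $\ell$.

\item \emph{Bounding $L$.}
For any $\varrho>0$,
\[
K(r(w))\mathbf 1_{r(w)<\varrho}\le\sum_{j\le N}K(|w-z_j|)\mathbf 1_{|w-z_j|<\varrho},
\]
and the right-hand side has integral at most $N\eta(\varrho)$. We split the domain of integration of $L$ into four parts.
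\begin{itemize}
\item Where $\delta=0$ and $r<\rho$, the contribution is at most $AN\eta(\rho)\le N$.
\item Where $\delta=0$ and $r\ge\rho$, we have $x_w\in S_n$. The contribution is at most $ATK^*(\rho)\operatorname{Leb}(S_n)=\nu\operatorname{Leb}(S_n)$.
\item Where $\delta>0$ and $r<\rho'$, we have $\delta\le1$. The contribution is at most $Ae^\nu N\eta(\rho')\le N$.
\item Where $\delta>0$ and $r\ge\rho'$, we use that $S_l$ has at most $2m$ boundary points. The contribution is at most $c_Am$, where
\[
c_A:=2AT\int_0^\infty K^*(\delta\vee\rho')e^{\nu\delta}d\delta<\infty .
\]
\end{itemize}
Hence $L\le2N+c_Am+\nu\operatorname{Leb}(S_n)$.
\end{enumerate}
Insert this bound and \eqref{eq:prodl} into \eqref{eq:mass}. The factors containing $\operatorname{Leb}(S_n)$ cancel, and we get
\[
I_n\le e^{(2+c_A)m}(e^2/A)^n .
\]
It remains to take $A=e^2/\varepsilon$.
\end{proof}

\section{Analytic dependence on the coefficients}

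We can now state the main result.

\begin{thm}\label{thm:main}
Let $z_1,\dots,z_m$ be distinct points of $D$, and let $q_n$ be defined by \eqref{eq:qn}.
\begin{enumerate}
\item For every $\varepsilon>0$, there is a constant $C_\varepsilon$ depending only on $\varepsilon,d,T,\omega,\lambda,\Lambda$ such that, for all $(a,b)\in\U_{\lambda,\Lambda}$ and $n\ge0$,
\begin{equation}\label{eq:main}
|q_n(y_\ob)|\le C_\varepsilon^m\,\varepsilon^n\,g(2\kappa\Gamma_\ob,y_\ob-h_\ob).
\end{equation}
The sum $q^{a,b}:=\sum_{n\ge0}q_n$ is a continuous function of $y_\ob$.
\item Under Assumption~\ref{ass:2}, $q^{a,b}$ is the density of $(u(z_1),\dots,u(z_m))$.
\item The map $(a,b)\mapsto q^{a,b}$ is holomorphic from $\U$ to $L^1((\R^d)^m)$. For each $y_\ob$, the function $(a,b)\mapsto q^{a,b}(y_\ob)$ is holomorphic on $\U$.
\end{enumerate}
\end{thm}

\begin{rem}
\begin{enumerate}
\item Item 2 applies to every weak solution, so it contains uniqueness in law. In the scalar H\"older case without drift, uniqueness is due to Han \cite{Han2}. Our proof does not use that result.
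\item The condition on $\re a$ is sharp. For $a=\alpha I$ and $b=0$, we have $q^{a,b}=g(\alpha\Gamma_\ob,\cdot-h_\ob)$, which ceases to be integrable when $\re\alpha=0$.
\item The statement cannot hold for the law of the whole field in total variation. Two different constant values of $a$ give mutually singular laws, as the quadratic variation in $x$ shows.
\end{enumerate}
\end{rem}

\begin{proof}
\begin{enumerate}
\item By \eqref{eq:H0}, $|q_n|\le C^{m+n}I_n\,g(2\kappa\Gamma_\ob,\cdot-h_\ob)$. Proposition~\ref{prop:In}, applied with $\varepsilon/C$, gives \eqref{eq:main}. For fixed $\z$, the inner integral in \eqref{eq:qn} is continuous in $y_\ob$ by \eqref{eq:point} and dominated convergence. By \eqref{eq:H0} and dominated convergence again, $q_n$ is continuous. The series converges uniformly.

\item Fix a bounded continuous $\varphi$. By \eqref{eq:Phi}, the family $(\Phi_s^\z)_{s<\tau}$ is uniformly integrable. The limits of Lemma~\ref{lem:limit} thus hold in $L^1$, and
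\begin{equation}\label{eq:rem}
\E|\Phi^\z_{\tau-}|\le C^N\|\varphi\|_\infty\prod_{i>m}K(r_i).
\end{equation}
Apply this to the family $(\z,w)$ and use item 3 of Lemma~\ref{lem:limit}. We see that $w\mapsto\E|\Psi^\z(w)|$ is integrable on $(0,\tau)\times\R$. We can therefore sum the identity of Lemma~\ref{lem:ito} over the intervals into which the observation times divide $[0,\tau)$. By item 1 of Lemma~\ref{lem:limit}, there is no jump at these times, so
\begin{equation}\label{eq:step}
\E[\Phi^\z_{\tau-}]=\Phi_0^\z+\int_{0<t_w<\tau}\E\big[\Phi^{(\z,w)}_{t_w-}\big]\,dw .
\end{equation}
Set $R_n:=\int_{\Delta_n}\E[\Phi^\z_{\tau-}]\prod_{i>m}dz_i$. By item 2 of Lemma~\ref{lem:limit}, $R_0=\E[\varphi(u(z_1),\dots,u(z_m))]$. Since $M_0(z_j)=h(z_j)$, integrating \eqref{eq:step} over $\Delta_n$ gives
\[
R_n=\int\varphi\,q_n\,dy_\ob+R_{n+1}.
\]
By \eqref{eq:rem} and Proposition~\ref{prop:In}, $|R_n|\le C^{m+n}\|\varphi\|_\infty I_n\to0$. Hence $R_0=\int\varphi\,q^{a,b}\,dy_\ob$.

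\item Consider a complex line $\vartheta\mapsto(a,b)+\vartheta(a',b')$ through a point of $\U$. The predictor $\mu_y$ does not depend on the coefficients. So $\Sigma_0(y)$ and the operators \eqref{eq:A} are affine in $\vartheta$, and $H_0^\z$ is holomorphic in $\vartheta$ as long as the pair stays in $\U$.

Every point of $\U$ has a neighbourhood contained in some $\U_{\lambda,\Lambda}$. On this neighbourhood the majorants \eqref{eq:point} and \eqref{eq:main} are uniform. By the theorems of Fubini and Morera, $q^{a,b}(y_\ob)$ is holomorphic along the line. It is locally bounded by a fixed Gaussian function of $y_\ob$, so Cauchy's inequalities show that its Taylor series in $\vartheta$ also converges in $L^1$. Finally, a locally bounded map between complex Banach spaces which is holomorphic along complex lines is holomorphic \cite[Section 8]{Mujica}.\qedhere
\end{enumerate}
\end{proof}

\subsection{Convergence of the perturbation series}

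Let $(a,b)\in\U$ be real, with $\lambda I\le a\le\bar\lambda I$ and $\lambda<\bar\lambda$. We introduce a coupling constant $\vartheta$ by setting
\[
a_\vartheta:=\bar\lambda I+\vartheta(a-\bar\lambda I),\qquad b_\vartheta:=\vartheta b .
\]
The value $\vartheta=0$ gives the linear equation with additive noise, and $\vartheta=1$ gives \eqref{eq:she}. Let $\sum_l\vartheta^lQ_l$ be the Taylor series of $q^{a_\vartheta,b_\vartheta}$ at $0$. Each operator \eqref{eq:A} contains a factor $\vartheta$. Thus $Q_l$ involves only $q_0,\dots,q_l$, and is a finite sum of integrals against the Gaussian law of the linear equation.

\begin{cor}\label{cor:series}
For every $R<\bar\lambda/(\bar\lambda-\lambda)$, there are constants $C',\kappa'$, independent of $m$ and of the observation points, such that
\[
|Q_l(y_\ob)|\le(C')^mR^{-l}\,g(\kappa'\Gamma_\ob,y_\ob-h_\ob),\qquad l\ge0 .
\]
In particular, the density of $(u(z_1),\dots,u(z_m))$ equals $\sum_lQ_l$, and the convergence is geometric, both uniformly and in $L^1$.
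\end{cor}

\begin{proof}
For $|\vartheta|\le R$, we have $\re a_\vartheta\ge(\bar\lambda-R(\bar\lambda-\lambda))I>0$. Apply Theorem~\ref{thm:main} and Cauchy's inequality on this disc. For the last assertion, take $R>1$.
\end{proof}

The radius $\bar\lambda/(\bar\lambda-\lambda)$ is optimal, as the example $a=\lambda I$, $b=0$ shows.

\subsection{Stability in total variation}

\begin{cor}\label{cor:stab}
There is $\kappa'$, depending only on $\lambda$ and $\Lambda$, such that for all $(a,b)$ and $(a',b')$ in $\U_{\lambda,\Lambda}$,
\[
\big|q^{a,b}(y_\ob)-q^{a',b'}(y_\ob)\big|\le C^m\,\|(a-a',b-b')\|\;g(\kappa'\Gamma_\ob,y_\ob-h_\ob).
\]
For real coefficients, the total variation distance between the two laws at any $m$ points is therefore at most $C^m\|(a-a',b-b')\|$.
\end{cor}

\begin{proof}
Let $\delta:=\|(a-a',b-b')\|>0$. The set $\U_{\lambda,\Lambda}$ is convex. If $\vartheta\in\C$ is within distance $\lambda/(2\delta)$ of $[0,1]$, then $(a,b)+\vartheta(a'-a,b'-b)$ belongs to $\U_{\lambda/2,\Lambda+\lambda}$. Cauchy's inequality and \eqref{eq:main} bound the derivative in $\vartheta$ on $[0,1]$, and we integrate it from $0$ to $1$.
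\end{proof}

Suppose in addition that $a$ and $a'$ are uniformly $\beta$-H\"older in $v$. Take $\omega(r)=r^{\varepsilon\beta}$ with $\varepsilon\in(0,1)$ and interpolate between the supremum norm and the H\"older norm. The total variation distance is then bounded by a constant times $\|a-a'\|_\infty^{1-\varepsilon}+\|b-b'\|_\infty$.

\subsection{Analyticity in time and additive functionals}

\begin{cor}\label{cor:time}
Suppose that $(a,b)\in\U$ is real and does not depend on $(t,x)$, that $u_0$ is constant, and that $u$ is a weak solution on $(0,\infty)\times\R$. Then the density of $u(t,x)$, as a function of $t>0$ with values in $L^1(\R^d)$, extends holomorphically to $\C\setminus(-\infty,0]$.
\end{cor}

\begin{proof}
The field $(s,x')\mapsto u(ts,x+\sqrt t\,x')$ is a weak solution with coefficients $(\sqrt t\,a,\,t\,b)$ and the same initial condition. So the density of $u(t,x)$ is $q^{\sqrt t\,a,\,tb}$, computed with $T=1$ and the single observation point $(1,0)$. This pair belongs to $\U$ whenever $\re\sqrt t>0$.
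\end{proof}

Since the constants in \eqref{eq:main} grow only geometrically in $m$, analyticity extends to some functionals of the whole field.

\begin{cor}\label{cor:laplace}
Let $V$ be a Borel function on $D\times\R^d$ such that $|V(z,v)|\le f(z)$ for some $f\in L^1(D)$. There is a holomorphic function $F$ on $\U$ such that, under Assumption~\ref{ass:2},
\[
\E\Big[\exp\int_DV(z,u(z))\,dz\Big]=F(a,b).
\]
\end{cor}

\begin{proof}
Define
\[
F(a,b):=1+\sum_{m\ge1}\frac1{m!}\int_{D^m}\int_{(\R^d)^m}q^{a,b}(y_\ob)\prod_{j\le m}V(z_j,y_j)\,dy_j\,dz_j .
\]
By \eqref{eq:main}, the $m$-th term is bounded by $(C\|f\|_{L^1})^m/m!$, locally uniformly on $\U$. So $F$ is holomorphic. The identity follows by expanding the exponential and using item 2 of Theorem~\ref{thm:main}.
\end{proof}

\section{Appendix: Proof of Lemma~\ref{lem:caloric}}\label{app:caloric}

The function $\psi$ vanishes for $t\ge T$. We extend it by zero to $t\le s$, and write $\|\psi\|$ for $\|\psi\|_s$. If $t_w>s$, then on $\{t\ge t_w\}$ only the points $z_j$ with $t_j>t_w$ contribute to $\psi$. Away from these points, their sum is a smooth solution of $(\partial_t+\frac12\partial_x^2)\psi=0$. Put $r_0:=2\sqrt T$.

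\subsection{Points close to a later point}

The box $B_i:=(t_i,t_i+r_i^2)\times(x_i-r_i,x_i+r_i)$ contains no point of $\z$. The interior estimate for the heat equation \cite[Section 2.3.3]{Evans}, with time reversed, gives
\begin{equation}\label{eq:interior}
|\psi(z_i)|\le Cr_i^{-3}\int_{B_i}|\psi| .
\end{equation}
Let $\varrho_i:=r_i/4$ and
\[
E_i:=(t_i+\varrho_i^2/2,\,t_i+\varrho_i^2)\times(x_i-\varrho_i,\,x_i+\varrho_i).
\]
This box has area $r_i^3/64$.

We claim that the boxes $E_i$, $i>m$, are pairwise disjoint. Suppose that $t_i<t_j$ and that $E_i$ meets $E_j$. Then $t_j+\varrho_j^2/2<t_i+\varrho_i^2$, so $t_j-t_i<\varrho_i^2$ and $\varrho_j<\sqrt2\,\varrho_i$. It follows that $|x_i-x_j|<\varrho_i+\varrho_j<3\varrho_i$. Hence $|z_j-z_i|<r_i$, which contradicts the definition of $r_i$.

Let $\mathcal M$ be the Hardy--Littlewood maximal operator for the balls of the parabolic metric. It is bounded on $L^2(\R^2)$ \cite[Chapter I]{Stein}. For $w\in E_i$, the box $B_i$ lies in the ball of centre $w$ and radius $2r_i$. So \eqref{eq:interior} gives $|\psi(z_i)|\le C\mathcal M\psi(w)$, and
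\begin{equation}\label{eq:near}
\sum_{i>m}r_i^3|\psi(z_i)|^2\le C\sum_{i>m}\int_{E_i}(\mathcal M\psi)^2\le C\|\psi\|^2 .
\end{equation}
Since $1/k(r)\le Cr^3$ for $r<r_0$, this bounds the part of \eqref{eq:bessel} where $r_i<r_0$.

\subsection{Points far from all later points}

Define
\[
G(x):=\int e^{-(x-x_{w'})^2/(8T)}|\psi(w')|\,dw' .
\]
By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:G}
G(x)^2\le C\int e^{-(x-x_{w'})^2/(8T)}|\psi(w')|^2\,dw' .
\end{equation}
Let $t_w>s$ and $r\ge r_0$, and suppose that $|x_j-x_w|\ge r$ for every $j$ with $t_j>t_w$. We claim that
\begin{equation}\label{eq:far}
|\psi(w)|\le Ce^{-r^2/(32T)}G(x_w).
\end{equation}
Take a smooth function $\chi$ of the space variable which equals $1$ within distance $r/2$ of $x_w$ and $0$ beyond distance $3r/4$, with $|\chi'|+|\chi''|\le C$. Then $\chi\psi$ is smooth on $\{t\ge t_w\}$ and vanishes for $t\ge T$. Duhamel's formula and an integration by parts give
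\[
\psi(w)=\int\Big[\partial_{x_{w'}}\big(p(w'-w)\chi'\big)-\tfrac12p(w'-w)\chi''\Big]\psi(w')\,dw' .
\]
On the support of the integrand, $\xi:=|x_{w'}-x_w|\ge r/2\ge\sqrt T$ and $t_{w'}-t_w\le T$. The bracket is therefore at most
\[
Ce^{-\xi^2/(4T)}\le Ce^{-r^2/(32T)}e^{-\xi^2/(8T)} .
\]
This proves \eqref{eq:far}.

If $r_i\ge r_0$, the distance from $z_i$ to any later point is attained by the space coordinate. So \eqref{eq:far} applies with $w=z_i$ and $r=r_i$. For the same reason, the positions $x_i$ of these points are $r_0$-separated. Using $1/k(r)\le Ce^{r^2/(16T)}$ and \eqref{eq:G}, we get
\[
\sum_{i>m,\ r_i\ge r_0}\frac{|\psi(z_i)|^2}{k(r_i)}\le C\sum_{i>m,\ r_i\ge r_0}G(x_i)^2\le C\|\psi\|^2 .
\]
Together with \eqref{eq:near}, this proves \eqref{eq:bessel}.

For \eqref{eq:L1}, let $\delta(x):=\min_{j\le N}|x-x_j|$. The part of $D$ where $\delta<r_0$ has area at most $2r_0TN$. By the Cauchy--Schwarz inequality, it contributes at most $C\sqrt N\|\psi\|$. By \eqref{eq:far} and \eqref{eq:G}, the rest contributes at most
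\[
CT\Big(\int e^{-\delta(x)^2/(16T)}dx\Big)^{1/2}\Big(\int G(x)^2dx\Big)^{1/2}\le C\sqrt N\|\psi\| .\tag*{\qed}
\]

\section{Appendix: Technicalities related to Lemma~\ref{lem:limit}}\label{app:limit}

We treat the three cases together. The family under consideration is $\z$, $\ob$ or $(\z,w)$ respectively, and $t$ is the time approached by $s$. Let $O:=\{j:t_j=t\}$ and $J:=J_t$, so that $J_s=O\cup J$ for $s<t$ close to $t$. In this appendix, constants may depend on the family.

Every switching point has time at least $t$. The operators $\A(z_i,y_i)$ therefore differentiate only with respect to $X_J$. Their coefficients are bounded and continuous in $y$. Denote their product by $P(y)$.

Fix an outcome for which the processes $M_\cdot(z_j)$ are continuous and $M_t(z_j)=u(z_j)$ for $j\in O$. Set $\epsilon:=(t-s)^{1/4}$ and make the change of variables
\[
y_O=(M_s)_O+\epsilon\,\xi .
\]
Let $S_\epsilon$ multiply the coordinates in $O$ by $\epsilon^{-1}$ and leave the others unchanged. Then
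\begin{equation}\label{eq:scaled}
\Phi_s=\iint\varphi(y_\ob)\,\Big[P(y)\,g\big(S_\epsilon\Sigma_s(y)S_\epsilon,(\xi,y_J-X_J)\big)\Big]_{X_J=(M_s)_J}\,d\xi\,dy_J .
\end{equation}

The points of $O$ have distinct positions, so $\epsilon^{-2}(\Gamma_s)_{OO}\to\pi^{-1/2}I$. The kernels $p(z_j-\cdot)$, $j\in J$, are bounded on $(s,t)\times\R$. Hence the block $(\Gamma_s)_{OJ}$ and the difference $(\Gamma_s)_{JJ}-\Gamma_t$ are of order $\epsilon^4$. Thus $S_\epsilon\Gamma_sS_\epsilon$ has a positive definite limit. Since $\lambda\Gamma_s\le\Sigma_s(y)\le\Lambda\Gamma_s$, the matrices $S_\epsilon\Sigma_s(y)S_\epsilon$ stay in a compact set of positive definite matrices. The integrand of \eqref{eq:scaled} is therefore dominated by a fixed Gaussian function of $(\xi,y_J)$.

Now fix $(\xi,y_J)$ and put $y':=((u(z_j))_{j\in O},y_J)$. Then $y\to y'$ as $s\uparrow t$. The coefficients $c_j(\cdot)$ in \eqref{eq:freeze} are bounded, so $\bar a_y-\bar a_{y'}\to0$ uniformly on $D$. With $B_s:=\epsilon^{-2}\Sigma_s(y')_{OO}$, we obtain
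\[
S_\epsilon\Sigma_s(y)S_\epsilon-\begin{pmatrix}B_s&0\\0&\Sigma_t(y_J)\end{pmatrix}\longrightarrow0 .
\]
By uniform continuity on compact sets, the difference between the integrand of \eqref{eq:scaled} and
\[
g(B_s,\xi)\;\varphi(y'_\ob)\,\Big[P(y')\,g\big(\Sigma_t(y_J),y_J-X_J\big)\Big]_{X_J=(M_t)_J}
\]
tends to zero. The matrix $B_s$ need not converge. However, it does not depend on $\xi$, so $\int g(B_s,\xi)\,d\xi=1$. Dominated convergence then gives
\[
\lim_{s\uparrow t}\Phi_s=\int\varphi(y'_\ob)\,\Big[P(y')\,g\big(\Sigma_t(y_J),y_J-X_J\big)\Big]_{X_J=(M_t)_J}\,dy_J .
\]
In the first case, the right-hand side is $\Phi_t^\z$. In the second case, $J$ is empty and it equals $\varphi(u(z_1),\dots,u(z_m))$. In the third case, adding $w$ to the family changes neither $\bar a_y$ on $\{t\ge t_w\}$ nor the operators of the other switching points. The new operator is evaluated at the value $u(w)$, so the right-hand side is $\Psi^\z(w)$.\qed

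\end{document}
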